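\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\calo}{{\mathcal O}}
\newcommand{\calv}{{\mathcal V}}
\newcommand{\cEnd}{{\mathcal E}nd}
\newcommand{\bbba}{{\mathbb A}}
\newcommand{\bbbn}{{\mathbb N}}
\newcommand{\bbbp}{{\mathbb P}}
\newcommand{\bbbz}{{\mathbb Z}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tE}{\widetilde E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{rems}[defn]{Remarks}
\newtheorem{sit}[defn]{}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{prob}[defn]{Problem}

\begin{document}

\title[Partial Atiyah Classes and Descent]{Partial Atiyah Classes and
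Applications to the Descent of Motivic Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14F42, 14J60, 19E08}

\begin{abstract}
We show that a vector bundle on a Jouanolou device of a smooth
projective variety need not descend to the variety. Equivalently, a
motivic vector bundle need not be algebraic. This answers a question of
Asok, Fasel and Hopkins. There are examples of rank $r$ on
$(\bbbp^1)^{2r}$ for every $r\ge 2$ and over every field of
characteristic different from $2$. In characteristic zero there are
examples of rank two on every product of two smooth projective surfaces,
and on some blow-up of every smooth projective variety of dimension at
least five.

The bundles are built from cokernels of nowhere vanishing sections. What
prevents them from descending is a Gram determinant, formed from traces
of products of the components of the Atiyah class on a product of
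varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$, and let
$\calv_r(X)$ be the set of isomorphism classes of vector bundles of rank
$r$ on $X$. By a lemma of Jouanolou \cite{Jou} there is a torsor
$\pi:\tX\to X$ under a vector bundle whose total space is affine. It is
called a {\em Jouanolou device\/} of $X$. Passing from $X$ to $\tX$
preserves the Picard group, the Chow groups and $K_0$, and it makes
vector bundles accessible to homotopy theory. Indeed, by the work of
Morel \cite{Mor} and Asok--Hoyois--Wendt \cite{AHW}, the set
$\calv_r(\tX)$ is the set $[X,\Gr_r]_{\bbba^1}$ of $\bbba^1$-homotopy
classes of maps to the infinite Grassmannian. Its elements are the {\em
motivic vector bundles\/} of rank $r$ on $X$.

Asok, Fasel and Hopkins \cite{AFH2} proposed to construct bundles of
small rank on $X$ in two steps, first producing a motivic bundle and
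then descending it along $\pi$. They carried out the first step for
Rees' topological bundles of rank two on projective spaces. The second
step leads to the question, recorded as \cite[Question 5.1.1]{AF},
whether
$$
\pi^*:\calv_r(X)\longrightarrow\calv_r(\tX)
$$
is always surjective. This is so for curves. It is announced in
\cite{AFH2} for projective surfaces over an infinite field and for
projective threefolds over an algebraically closed field; see also
\cite[\S 5.1]{AF}. These statements parallel the existence theorems of
Schwarzenberger \cite{Sch}, Atiyah--Rees \cite{AR} and
B\u anic\u a--Putinar \cite{BP} for algebraic structures on topological
bundles. As pointed out in the introduction of \cite{AFH2}, no smooth
variety was known for which $\pi^*$ fails to be surjective. The
obstructions to algebraizability found in \cite{AFH1} cannot provide
one, since they already obstruct the existence of a motivic bundle.

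We will show that {\em surjectivity fails in dimension four}. The
simplest example lives on $X=(\bbbp^1)^4$. The product $Z$ of the two
diagonals in $(\bbbp^1\times\bbbp^1)\times(\bbbp^1\times\bbbp^1)$ is cut
out by a section of $\calo(1,1,0,0)$ and a section of $\calo(0,0,1,1)$.
The line bundle $\calo(1,-1,1,-1)$ is trivial on $Z$, and on the affine
variety $\tX$ a trivialization over $\pi^{-1}(Z)$ extends to a global
section. The three sections have no common zero, so that
\begin{equation}\label{eq:example}
\tE=\pi^*\big(\calo(1,1,0,0)\oplus\calo(0,0,1,1)\oplus
\calo(1,-1,1,-1)\big)\big/\calo_{\tX}
\end{equation}
is a vector bundle of rank two. If $2$ is invertible in $k$, then its
class in $K_0(\tX)=K_0(X)$ is not the class of any bundle of rank two
on $X$.

Let us indicate the reason. For a bundle $E$ on $X$, the Atiyah class
$\At(E)\in H^1(X,\cEnd\, E\otimes\Omega^1_X)$ of \cite{At} has one
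component $y_i$ for each factor of $X$. These components commute with
each other. This is a case of the centrality of the relative Atiyah
class, see \cite{Ill} and \cite[\S 3]{BF}, and it is closely related to
Kapranov's cohomological Bianchi identity \cite{Kap}. If $E$ has rank
two, then traces of products of the $y_i$ also obey the trace identities
of $2\times2$ matrices. Together these facts imply
$$
\det\begin{pmatrix}
\Tr(1)&\Tr(y_3)&\Tr(y_4)\\
\Tr(y_1)&\Tr(y_1y_3)&\Tr(y_1y_4)\\
\Tr(y_2)&\Tr(y_2y_3)&\Tr(y_2y_4)
\end{pmatrix}=0\quad\text{in}\quad H^4(X,\Omega^4_X)\cong k\,,
$$
just as if $E$ were a sum of two line bundles. The entries depend only
on the class of $E$ in $K_0(X)$, and for the class of
(\ref{eq:example}) the determinant equals $-4$. On $\tX$ the same
argument gives no condition, as an affine variety has no higher coherent
cohomology.

The relation has an analogue in every rank and on every product of
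smooth projective varieties. We deduce from it that, in characteristic
different from $2$, {\em descent fails in rank $r$ on $(\bbbp^1)^n$
whenever $r\ge2$ and $n\ge 2r$}, and that {\em no fixed number of
trivial summands suffices to make every motivic bundle algebraic}. In
characteristic zero we show that {\em descent fails in rank two on every
product of two smooth projective surfaces, and on a suitable blow-up of
every smooth projective variety of dimension at least five}. Our
examples do not cover characteristic $2$, and we obtain nothing for
$X=\bbbp^n$. In particular, we do not decide whether the Rees bundles
are algebraic.

The paper is arranged as follows. In Section 2 we introduce the partial
Atiyah classes, check on cocycles that they commute, and collect the
properties of their traces. Section 3 contains the determinantal
relation and its numerical form on products of projective spaces. In
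Section 4 we construct the motivic bundles and prove the results just
described. An Appendix supplies the algebraic lemma on Gram determinants
that is used in Section 3. No $\bbba^1$-homotopy theory enters the
proofs.

\subsection*{General notation}
Varieties are geometrically integral and defined over a field $k$.
Differential forms are taken relative to $k$. The class of a vector
bundle $E$ in the Grothendieck group $K_0(X)$ is written $[E]$. A bundle
on a Jouanolou device $\pi:\tX\to X$ {\em descends\/} if it is
isomorphic to $\pi^*E$ for some vector bundle $E$ on $X$.

The standard basis of $\bbbz^n$ is $\ve_1,\ldots,\ve_n$. For
$m\in\bbbn^n$ and commuting elements $z_1,\ldots,z_n$ of a ring we put
$z^m=z_1^{m_1}\cdots z_n^{m_n}$, with the convention $0^0=1$.
Inequalities between multi-indices are meant componentwise. On a product
of $n$ projective spaces, $\calo(a)$ is the line bundle of multidegree
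$a\in\bbbz^n$.

\section{Partial Atiyah classes}

Throughout this section $X=X_1\times\cdots\times X_n$ is a product of
smooth projective varieties and $E$ is a vector bundle of rank $r$ on
$X$. We write $\Omega_i$ for the pullback of $\Omega^1_{X_i}$ to $X$, so
that $\Omega^1_X=\bigoplus_i\Omega_i$. The characteristic of $k$ is
arbitrary.

\subsection*{Atiyah classes on a product}

\begin{sit}\label{cup}
For a vector bundle $F$ on $X$ set
$$
A(F):=\bigoplus_{q\ge0}H^q(X,F\otimes\Omega^q_X)\,.
$$
Cup product and exterior product give associative pairings
$A(F)\times A(G)\to A(F\otimes G)$. If $u\in A(F)$ and $v\in A(G)$ have
degrees $p$ and $q$, then interchanging them produces the sign
$(-1)^{pq}$ twice, once from cohomology and once from the forms. Hence
the interchange $F\otimes G\to G\otimes F$ carries $u\cdot v$ to
$v\cdot u$, {\em without any sign}.

In particular $R(X):=A(\calo_X)$ is a commutative ring. Composition of
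endomorphisms makes $A(\cEnd\,E)$ an associative ring with unit, and the
trace of endomorphisms induces an additive map
$\Tr:A(\cEnd\,E)\to R(X)$.
\end{sit}

\begin{sit}\label{cocycles}
The exterior derivative on $\Omega^\bullet_X$ is a sum
$d_1+\cdots+d_n$, where $d_i$ is the odd derivation that differentiates
along $X_i$. Choose an affine covering $(U_\alpha)$ of $X$ and a frame
of $E$ on each $U_\alpha$. Let $\nabla^i_\alpha$ be the operator on
$E\otimes\Omega_X^\bullet|_{U_\alpha}$ that applies $d_i$ to the
coefficients with respect to this frame.

We let sections of $\cEnd\,E\otimes\Omega^\bullet_X$ act on
$E\otimes\Omega^\bullet_X$ by left multiplication, and we identify them
with the resulting operators. By the product rule,
$$
a^i_{\alpha\beta}:=\nabla^i_\beta-\nabla^i_\alpha
\in\Gamma(U_\alpha\cap U_\beta,\,\cEnd\,E\otimes\Omega_i)\,.
$$
These sections form a \v Cech cocycle, and a change of frames alters it
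by a coboundary.
\end{sit}

\begin{defn}
The class $y_i=y_i(E)\in H^1(X,\cEnd\,E\otimes\Omega^1_X)$ of the
cocycle $(a^i_{\alpha\beta})$ is the $i^{th}$ {\em partial Atiyah
class\/} of $E$.
\end{defn}

Thus $y_1+\cdots+y_n$ is the Atiyah class $\At(E)$, and $y_i$ is the
Atiyah class of $E$ relative to the projection that forgets $X_i$. The
next statement is the case of centrality, cf.\ \cite[\S 3]{BF}, that we
need. We verify it directly, so as to have it over any field.

\begin{prop}\label{commute}
In the ring $A(\cEnd\,E)$, the class $y_i$ commutes with every element
of $H^1(X,\cEnd\,E\otimes\Omega^1_X)$. In particular, $y_1,\ldots,y_n$
generate a commutative subring.
\end{prop}

\begin{proof}
Let $(b_{\alpha\beta})$ be a cocycle with values in
$\cEnd\,E\otimes\Omega^1_X$, and omit the index $i$ from the notation.
Consider the operators
$$
c_{\alpha\beta}:=\nabla_\alpha\, b_{\alpha\beta}
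+b_{\alpha\beta}\nabla_\beta
=(\nabla_\alpha\, b_{\alpha\beta}+b_{\alpha\beta}\nabla_\alpha)
+b_{\alpha\beta}\,a_{\alpha\beta}\,.
$$
In the frame on $U_\alpha$, the term in parentheses is left
multiplication by the matrix $d_ib_{\alpha\beta}$. Therefore
$(c_{\alpha\beta})$ is a cochain with values in
$\cEnd\,E\otimes\Omega^2_X$. Using
$b_{\alpha\gamma}=b_{\alpha\beta}+b_{\beta\gamma}$ we find
\begin{align*}
c_{\beta\gamma}-c_{\alpha\gamma}+c_{\alpha\beta}
&=(\nabla_\beta-\nabla_\alpha)\,b_{\beta\gamma}
-b_{\alpha\beta}\,(\nabla_\gamma-\nabla_\beta)\\
&=a_{\alpha\beta}\,b_{\beta\gamma}-b_{\alpha\beta}\,a_{\beta\gamma}\,.
\end{align*}
The last expression represents $y_i\cdot[b]-[b]\cdot y_i$, which is
consequently zero.
\end{proof}

\subsection*{Traces}
For $m\in\bbbn^n$ we put
$$
\tau_m(E):=\Tr(y_1^{m_1}\cdots y_n^{m_n})\in R(X)\,.
$$

\begin{lem}\label{traces}
{\em 1.} The map $E\mapsto\tau_m(E)$ extends to a group homomorphism
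$\tau_m:K_0(X)\to R(X)$.

{\em 2.} If $f=f_1\times\cdots\times f_n:X'\to X$ is a product of
morphisms of smooth projective varieties, then
$\tau_m(f^*\xi)=f^*\tau_m(\xi)$ for all $\xi\in K_0(X)$.

{\em 3.} If $L=L_1\boxtimes\cdots\boxtimes L_n$ is an exterior product
of line bundles and $l_i\in R(X)$ is the pullback of $\At(L_i)$, then
$\tau_m(L)=l^m$.
\end{lem}

\begin{proof}
Given an exact sequence $0\to E'\to E\to E''\to0$ of vector bundles,
choose frames of $E$ that extend frames of $E'$. The matrices
$a^i_{\alpha\beta}$ are then block triangular, and their diagonal blocks
are the corresponding cocycles for $E'$ and $E''$. The same holds for
their cup products, and taking traces gives (1).

For (2) use the pulled back frames, and note that the differential of
$f$ respects the decompositions of $\Omega^1_X$ and $\Omega^1_{X'}$. For
(3) use products of local generators of the $L_i$. This gives
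$y_i(L)=l_i$.
\end{proof}

\begin{sit}\label{frob}
For a permutation $\sigma$ of $\{0,\ldots,r\}$ and endomorphisms
$z_0,\ldots,z_r$ of a free module $P$ of rank $r$ over a commutative
ring, set
$$
T_\sigma(z_0,\ldots,z_r):=\prod_{(i_1\ldots i_s)}
\Tr(z_{i_1}\cdots z_{i_s})\,.
$$
The product runs over the cycles of $\sigma$, including those of length
one. We recall the fundamental trace identity
\begin{equation}\label{eq:frob}
\sum_\sigma\sgn(\sigma)\,T_\sigma(z_0,\ldots,z_r)=0\,,
\end{equation}
which goes back to Frobenius; see \cite{Pro,Raz}. It holds because the
left hand side is the trace of $z_0\otimes\cdots\otimes z_r$ composed
with $\sum_\sigma\sgn(\sigma)\sigma$, and the latter operator is zero on
$P^{\otimes(r+1)}$.
\end{sit}

\begin{lem}\label{frobcoh}
The identity {\em (\ref{eq:frob})} holds in $R(X)$ for all
$z_0,\ldots,z_r\in A(\cEnd\,E)$.
\end{lem}

\begin{proof}
Each $T_\sigma$ defines an $\calo_X$-linear map
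$(\cEnd\,E)^{\otimes(r+1)}\to\calo_X$, and the alternating sum of these
maps is zero by \ref{frob}. Apply them to the product of
$z_0,\ldots,z_r$ in $A\big((\cEnd\,E)^{\otimes(r+1)}\big)$. The map
$T_\sigma$ first rearranges the tensor factors according to the cycles
of $\sigma$, then composes within each cycle and takes traces. By
\ref{cup} the rearrangement introduces no sign. So the image of this
product is $\prod\Tr(z_{i_1}\cdots z_{i_s})$, as required.
\end{proof}

\section{The determinantal relation}

We keep the notation of the preceding section. Combining its results
with the lemma of the Appendix, we obtain a necessary condition for an
element of $K_0(X)$ to be the class of a bundle of rank $r$.

\begin{prop}\label{gram}
Let $E$ be a vector bundle of rank $r$ on $X=X_1\times\cdots\times X_n$.
For all multi-indices $p_0,\ldots,p_r,q_0,\ldots,q_r\in\bbbn^n$ one has
$$
\det\big(\tau_{p_i+q_j}(E)\big)_{0\le i,j\le r}=0
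\quad\text{in}\quad R(X)\,.
$$
\end{prop}

\begin{proof}
The subring $B\subseteq A(\cEnd\,E)$ generated by $y_1,\ldots,y_n$ is
commutative by \ref{commute}. The map $\Tr:B\to R(X)$ satisfies
(\ref{eq:frob}) by \ref{frobcoh}. Now apply \ref{algebra} with
$u_i=y^{p_i}$ and $v_j=y^{q_j}$.
\end{proof}

\begin{sit}\label{moments}
Assume that $X=\bbbp^{N_1}\times\cdots\times\bbbp^{N_n}$, and let
$h_i\in R(X)$ be the Atiyah class of $\calo(\ve_i)$. In any
characteristic,
$$
R(X)=k[h_1,\ldots,h_n]/(h_1^{N_1+1},\ldots,h_n^{N_n+1})\,.
$$
To a finite sum $\xi=\sum_aw_a[\calo(a)]$ with $w_a\in\bbbz$ we attach
the {\em moments\/}
$$
\mu_m:=\sum_aw_a\,a^m\in\bbbz\,,\qquad m\in\bbbn^n\,.
$$
The Atiyah class of a line bundle is additive under tensor products.
Hence \ref{traces} gives $\tau_m(\xi)=\mu_mh^m$.
\end{sit}

\begin{cor}\label{numerical}
In the situation of {\em \ref{moments}}, assume that $\xi$ is the class
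of a vector bundle of rank $r$ on $X$. If
$p_0,\ldots,p_r,q_0,\ldots,q_r\in\bbbn^n$ satisfy
$$
m:=\sum_{i=0}^r(p_i+q_i)\le(N_1,\ldots,N_n)\,,
$$
then the integer $\det(\mu_{p_i+q_j})_{0\le i,j\le r}$ is zero in $k$.
\end{cor}

\begin{proof}
The determinant in \ref{gram} equals $\det(\mu_{p_i+q_j})\cdot h^m$, and
$h^m\ne0$.
\end{proof}

\begin{rems}\label{limits}
1. In characteristic $p>0$ the determinant in \ref{numerical} need not
vanish in $\bbbz$. This is shown by bundles of the kind studied by Ran
and Rathmann \cite{RR}. Let $Q=\calo^3/\calo(-1,0)$ on
$\bbbp^2\times\bbbp^2$, where the second plane is taken to be dual to
the first. On the incidence divisor $D$ there is a surjection
$Q\to\calo_D(0,1)$. Hence the Frobenius pullback of $Q$ maps onto
$\calo_D(0,p)$. The kernel is a bundle of rank two with class
$$
3[\calo]-[\calo(-p,0)]-[\calo(0,p)]+[\calo(-1,p-1)]\,.
$$
If both the rows and the columns are indexed by $0,\ve_1,\ve_2$, then
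the determinant of its moments is $6p^2(p-1)$.

2. For $X=\bbbp^N$ in characteristic zero, $\tau_m(E)$ is up to
normalization the $m^{th}$ power sum of the $r$ Chern roots of $E$. In
this case \ref{gram} follows from the splitting principle, and it holds
for motivic bundles as well. It is the presence of several factors that
gives new conditions.
\end{rems}

\section{Applications to descent}

In this section $\pi:\tX\to X$ denotes an arbitrary Jouanolou device of
the smooth projective variety under consideration. Our main result is
the following theorem.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic different from $2$. Let $r\ge2$ and
$X=(\bbbp^1)^n$ with $n\ge2r$. Then
$\pi^*:\calv_r(X)\to\calv_r(\tX)$ is not surjective. In other words,
$X$ carries a motivic vector bundle of rank $r$ that is not algebraic.
\end{theorem}

In rank two and dimension four we obtain many more examples.

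\begin{theorem}\label{surfaces}
The map $\pi^*:\calv_2(X)\to\calv_2(\tX)$ is not surjective in either of
the following cases.

{\em 1.} The characteristic of $k$ is different from $2$ and $3$, and
$X=\bbbp^2\times\bbbp^2$.

{\em 2.} The characteristic of $k$ is zero, and $X$ is a product of two
smooth projective surfaces.
\end{theorem}

Both proofs use the fact that $\pi^*:K_0(X)\to K_0(\tX)$ is bijective.
This is homotopy invariance for a flat morphism of regular varieties
whose fibres are affine spaces, see \cite[\S 7, 4.1]{Qui}. Accordingly
we regard the class of a bundle on $\tX$ as an element of $K_0(X)$. If
the bundle descends, then this element is the class of a bundle of the
same rank on $X$.

The bundles come from a variant of Serre's construction \cite{Ser}. The
different behaviour of that construction on affine and on projective
varieties also plays a role in the study of diagonals in \cite{PSP}.

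\begin{lem}\label{construct}
Let $V$ be a vector bundle of rank $r$ on $X$, and let $Z$ be the
reduced zero locus of a section $s$ of $V$. If $M$ is a line bundle on
$X$ that is trivial on $Z$, then there is a vector bundle of rank $r$ on
$\tX$ with class $[V]+[M]-[\calo]$.
\end{lem}

\begin{proof}
Pull back a generator of $M|_Z$ to the closed subscheme $\pi^{-1}(Z)$ of
$\tX$. Since $\tX$ is affine, it extends to a global section $u$ of
$\pi^*M$. The section $(\pi^*s,u)$ of $\pi^*(V\oplus M)$ vanishes
nowhere. Its cokernel is therefore locally free of rank $r$, and it has
the stated class.
\end{proof}

\subsection*{Products of projective lines}

\begin{sit}\label{basic}
Let $X=(\bbbp^1)^n$ with $n\ge4$, and write its points as
$(x_1,\ldots,x_n)$. The locus $Z=\{x_1=x_2,\ x_3=x_4\}$ is the zero
locus of a section of $\calo(\ve_1+\ve_2)\oplus\calo(\ve_3+\ve_4)$. The
line bundle $\calo(\ve_1-\ve_2+\ve_3-\ve_4)$ is trivial on $Z$. By
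\ref{construct} there is a bundle $\tE$ of rank two on $\tX$ with class
$$
[\calo(\ve_1+\ve_2)]+[\calo(\ve_3+\ve_4)]
+[\calo(\ve_1-\ve_2+\ve_3-\ve_4)]-[\calo]\,.
$$
Form the matrix of moments $\mu_{p+q}$ of this sum, with rows indexed by
$p=0,\ve_1,\ve_2$ and columns by $q=0,\ve_3,\ve_4$. It is
$$
\Xi=\begin{pmatrix}2&2&0\\2&1&-1\\0&-1&1\end{pmatrix},
\qquad\text{and}\qquad\det\Xi=-4\,.
$$
\end{sit}

\begin{proof}[Proof of Theorem {\em \ref{main}}]
With $\tE$ as in \ref{basic}, consider the bundle of rank $r$
$$
\tE_r:=\tE\oplus\bigoplus_{s=3}^r\pi^*\calo(\ve_{2s-1}+\ve_{2s})\,.
$$
We take
\begin{align*}
(p_0,\ldots,p_r)&=(0,\ve_1,\ve_2,\ve_5,\ve_7,\ldots,\ve_{2r-1})\,,\\
(q_0,\ldots,q_r)&=(0,\ve_3,\ve_4,\ve_6,\ve_8,\ldots,\ve_{2r})\,,
\end{align*}
where for $r=2$ only the first three entries occur. The sum of these
multi-indices is $\ve_1+\cdots+\ve_{2r}\le(1,\ldots,1)$. The
corresponding matrix of moments of $[\tE_r]$ is
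$$
(\mu_{p_i+q_j})=\begin{pmatrix}
r&2&0&e^t\\ 2&1&-1&0\\ 0&-1&1&0\\ e&0&0&I_{r-2}
\end{pmatrix},
$$
where $e$ is the column with $r-2$ entries equal to $1$. Subtract the
last $r-2$ rows from the first. The result is block triangular with
diagonal blocks $\Xi$ and $I_{r-2}$, so the determinant is $-4$. This is
not zero in $k$. By \ref{numerical}, $[\tE_r]$ is not the class of a
bundle of rank $r$ on $X$, and so $\tE_r$ does not descend.
\end{proof}

\begin{rem}
On the standard Jouanolou device the section $u$ used for $\tE$ can be
written down. A point of this device is a tuple of idempotent
$2\times2$ matrices $P_1,\ldots,P_n$ of rank one, and $\pi$ sends it to
the tuple of their images $\Lambda_1,\ldots,\Lambda_n$. One may take for
$u$ the homomorphism
$$
P_2\otimes P_4:\Lambda_1\otimes\Lambda_3\longrightarrow
\Lambda_2\otimes\Lambda_4\,,
$$
which is the identity where $\Lambda_1=\Lambda_2$ and
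$\Lambda_3=\Lambda_4$. In particular, the example is defined over
$\bbbz$.
\end{rem}

One might hope that descent is restored after adding a few trivial
summands. The next result shows that their number cannot be bounded
independently of $X$.

\begin{theorem}\label{stable}
Assume that the characteristic of $k$ is not $2$. For every $m\ge1$ and
$X=(\bbbp^1)^{6m}$ there is a bundle $F$ of rank $2m$ on $\tX$ such that
$F\oplus\calo_{\tX}^{\,j}$ does not descend for any $0\le j<m$.
\end{theorem}

\begin{proof}
Divide the factors of $X$ into $m$ groups of six. Denote the basis
vectors belonging to the $s^{th}$ group by
$\ve^s_1,\ldots,\ve^s_6$. Let $\tE^{(s)}$ be the bundle of \ref{basic},
formed with the first four factors of this group, and set
$$
F:=\bigoplus_{s=1}^m\tE^{(s)}\otimes\pi^*\calo(\ve^s_5+\ve^s_6)\,.
$$
Consider the $3m\times3m$ matrix of moments of $[F]+j[\calo]$ with rows
indexed by $\ve^s_5,\ve^s_1,\ve^s_2$ and columns by
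$\ve^s_6,\ve^s_3,\ve^s_4$, for $1\le s\le m$.

The term $j[\calo]$ contributes nothing to this matrix. The class of the
$s^{th}$ summand of $F$ is a signed sum of four line bundles. They have
degree $0$ on all factors outside the $s^{th}$ group, and degree $1$ on
the last two factors of that group. It follows that the matrix is block
diagonal with $m$ blocks equal to $\Xi$, and so it is invertible over
$k$.

The bundle $F\oplus\calo_{\tX}^{\,j}$ has rank $r=2m+j<3m$. Hence the
matrix has a minor of size $r+1$ that is nonzero in $k$. The
multi-indices of its rows and columns are distinct basis vectors, so
their sum is at most $(1,\ldots,1)$. The claim now follows from
\ref{numerical}.
\end{proof}

\subsection*{Products of surfaces}

\begin{sit}\label{planes}
On $\bbbp^2\times\bbbp^2$ let $Q=\calo^3/\calo(-1,0)$. The composition
$\calo(0,-1)\to\calo^3\to Q$ is a section of the bundle $Q(0,1)$ of rank
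two. It vanishes exactly on the diagonal, where $\calo(1,-1)$ is
trivial. Put
$$
\eta:=[Q(0,1)]+[\calo(1,-1)]-[\calo]
=3[\calo(0,1)]-[\calo(-1,1)]+[\calo(1,-1)]-[\calo]\,.
$$
The hypotheses of \ref{construct} are preserved by pullback. Thus, for
every smooth projective variety $X$ and every morphism
$f:X\to\bbbp^2\times\bbbp^2$, there is a bundle of rank two on $\tX$
with class $f^*\eta$.

With rows and columns indexed by $(p_0,p_1,p_2)=(0,\ve_1,\ve_2)$, the
moments of $\eta$ give
\begin{equation}\label{eq:eta}
\det\big(\tau_{p_i+p_j}(\eta)\big)
=\det\begin{pmatrix}2&2&1\\2&0&0\\1&0&3\end{pmatrix}h_1^2h_2^2
=-12\,h_1^2h_2^2\,.
\end{equation}
\end{sit}

\begin{lem}\label{pullback}
Assume that $k$ has characteristic zero. Let $f_i:S_i\to\bbbp^2$,
$i=1,2$, be finite morphisms from smooth projective surfaces, and let
$f=f_1\times f_2$. Then $f^*\eta$ is not the class of a vector bundle of
rank two on $S_1\times S_2$.
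\end{lem}

\begin{proof}
By \ref{traces}\,(2) and (\ref{eq:eta}) we have
$$
\det\big(\tau_{p_i+p_j}(f^*\eta)\big)=-12\,f^*(h_1^2h_2^2)\,.
$$
The map $f^*$ is injective on $H^4(\Omega^4)$, because its composition
with the trace map of the finite morphism $f$ is multiplication by
$\deg f$. So the determinant is not zero, and \ref{gram} gives the
claim.
\end{proof}

\begin{proof}[Proof of Theorem {\em \ref{surfaces}}]
In case (1), the bundle with class $\eta$ provided by \ref{planes} does
not descend, by (\ref{eq:eta}) and \ref{gram}. In case (2) write
$X=S_1\times S_2$ and choose finite projections $f_i:S_i\to\bbbp^2$. The
bundle with class $(f_1\times f_2)^*\eta$ provided by \ref{planes} does
not descend, by \ref{pullback}.
\end{proof}

Although the obstruction is defined on products, it is enough that a
suitable product lies in $X$. This has the following consequence.

\begin{cor}\label{birational}
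Let $Y$ be a smooth projective variety of dimension $n\ge5$ over a field
of characteristic zero. There is a composition $X\to Y$ of blow-ups with
smooth centres such that $\pi^*:\calv_2(X)\to\calv_2(\tX)$ is not
surjective.
\end{cor}

\begin{proof}
Let $S\subseteq Y$ be the smooth surface cut out by $n-2$ general
sections of a very ample line bundle. These sections embed the blow-up
$Y'$ of $Y$ along $S$ into $Y\times\bbbp^{n-3}$, and the exceptional
divisor is $S\times\bbbp^{n-3}$. As $n-3\ge2$, we may choose a plane in
$\bbbp^{n-3}$ and set $W:=S\times\bbbp^2\subseteq Y'$.

Three further general sections have no common zero on $S$. They define a
rational map $Y\dashrightarrow\bbbp^2$ that is regular along $S$ and
restricts to a finite morphism $f_1:S\to\bbbp^2$. Together with a linear
projection of $\bbbp^{n-3}$ onto the chosen plane, this gives a rational
map $Y'\dashrightarrow\bbbp^2\times\bbbp^2$ that is regular along $W$
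and restricts there to $f_1\times\mathrm{id}$.

By \cite{Hir} this map becomes a morphism $f:X\to\bbbp^2\times\bbbp^2$
after a sequence of blow-ups whose centres are smooth and lie over its
locus of indeterminacy. In particular $W$ embeds into $X$. By
\ref{planes} there is a bundle of rank two on $\tX$ with class
$f^*\eta$. If it descended to a bundle $E$ on $X$, then $E|_W$ would
have class $(f_1\times\mathrm{id})^*\eta$, contrary to \ref{pullback}.
\end{proof}

The determinants of our examples are even, and by \ref{limits}\,(2) the
relation gives no condition on a single projective space in
characteristic zero. So the following cases of the question remain open.

\begin{prob}
Is there a smooth projective variety over a field of characteristic $2$
for which $\pi^*$ is not surjective? Is $\pi^*$ surjective for
$X=\bbbp^n$ when $n\ge4$?
\end{prob}

\section{Appendix: Traces and Gram determinants}

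Let $B$ and $R$ be commutative rings and let $t:B\to R$ be an additive
map. We call $t$ an {\em $r$-trace\/} if it satisfies (\ref{eq:frob}),
that is, if
$$
\sum_\sigma\sgn(\sigma)\prod_{c}\,t\Big(\prod_{i\in c}z_i\Big)=0
\qquad\text{for all }z_0,\ldots,z_r\in B\,.
$$
Here $\sigma$ runs over the permutations of $\{0,\ldots,r\}$ and $c$
over the cycles of $\sigma$. For instance, the sum of the coordinates is
an $r$-trace on $B=R^r$, as one sees by applying \ref{frob} to diagonal
matrices.

Such maps are essentially the Frobenius $r$-homomorphisms of Buchstaber
and Rees \cite{BR}. In characteristic zero they are described by
symmetric products, see \cite{BR} and also \cite{Vac}, and the lemma
below can be read off from that description. We give an argument that
uses no denominators, since \ref{main} requires it also when the
characteristic divides $r!$.

\begin{lem}\label{algebra}
If $t:B\to R$ is an $r$-trace, then
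$$
\det\big(t(u_iv_j)\big)_{0\le i,j\le r}=0
\qquad\text{for all }u_0,\ldots,u_r,v_0,\ldots,v_r\in B\,.
$$
\end{lem}

\begin{proof}
Put $N=2r+2$ and rename the given elements $w_1,\ldots,w_N$. For a
partition $P$ of the set $\{1,\ldots,N\}$ into $|P|$ nonempty blocks let
$$
t_P:=\prod_{I\in P}t\Big(\prod_{\nu\in I}w_\nu\Big)\,.
$$
The determinant is a signed sum of terms $t_P$ in which $P$ is a
partition into pairs.

Suppose that $|P|>r$. Choose $r+1$ blocks of $P$, apply the defining
identity to the products of the $w_\nu$ over these blocks, and multiply
by the factors of $t_P$ belonging to the remaining blocks. The identity
permutation contributes $t_P$. Every other permutation contributes a
term $\pm t_{P'}$ with $|P'|<|P|$. Making such a choice once and for all
for each $P$, and iterating, we arrive at a formula
\begin{equation}\label{eq:universal}
\det\big(t(u_iv_j)\big)=\sum_{|P|\le r}n_P\,t_P\,.
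\end{equation}
The integers $n_P$ in it do not depend on $B$, $R$, $t$ or the elements
$w_\nu$. It remains to show that they are all zero.

To this end take for $R$ the polynomial ring over $\bbbz$ in variables
$w_{\nu s}$, where $1\le\nu\le N$ and $1\le s\le r$. Let $t$ be the sum
of the coordinates on $B=R^r$, and let
$w_\nu=(w_{\nu1},\ldots,w_{\nu r})$. The matrix $(t(u_iv_j))$ is now the
product of an $(r+1)\times r$ matrix and an $r\times(r+1)$ matrix, so
the left hand side of (\ref{eq:universal}) vanishes.

Assume that some $n_P$ is nonzero, and among such partitions choose one,
$P_0$, with the largest number of blocks. As $|P_0|\le r$, there is a
map $\varphi:\{1,\ldots,N\}\to\{1,\ldots,r\}$ whose nonempty fibres are
the blocks of $P_0$. The monomial $\prod_\nu w_{\nu,\varphi(\nu)}$ has
coefficient $1$ in $t_P$ if $P$ refines $P_0$, and coefficient $0$
otherwise. A proper refinement of $P_0$ has more blocks, and so does not
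occur in (\ref{eq:universal}). Hence this monomial has coefficient
$n_{P_0}\ne0$ on the right hand side, which is a contradiction.
\end{proof}

\end{document}
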